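\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[a4paper,margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\sS}{\mathsf S}
\newcommand{\sT}{\mathsf T}
\newcommand{\K}{\mathbb K}
\newcommand{\eps}{\varepsilon}

\title{\bf The scaling limits of triangulated spheres\\ with local weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The random geometry approach to quantum gravity needs local models of random triangulations whose scaling limit is a manifold of dimension three or four. For every $d\ge3$ we determine all scaling limits of random triangulated $d$-spheres defined by finitely many local constraints and local Boltzmann weights. We assume that the weights are rational, that the rescaling is computable, and that the topology can be certified, which is automatic for $d=3$. A law on metric measure spaces then occurs exactly when it is the limit of a computable sequence and is carried by limits of simply connected length spaces. The constraints can always be chosen so that every weight of finite range gives the same limit. Each such law, for instance that of the round $4$-sphere, is also a limit of the sum over \emph{all} triangulations of $S^d$, for a local action whose coupling grows like $\log^2N$ with the volume $N$. Finally, in every dimension $d\ge3$ we construct a local model that is encoded by trees, is exactly enumerable with exponential growth, and converges to a random self-similar space homeomorphic to $S^d$.
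\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Random geometry above two dimensions}

Large random planar maps converge to the Brownian sphere, and the limit is insensitive to many details of the model \cite{LeGall,Miermont13}. Budd and Lionni \cite{BL} stressed the absence of any comparable example with the topology of a manifold of dimension three or more. They proposed to search among restricted families of triangulations that are exponentially bounded, carry a certificate of their topology, are encoded by trees, and avoid the crumpled and branched polymer phases of Dynamical Triangulations. Their triple-trees are a candidate, studied numerically in \cite{BN}. Other candidates built from trees appear in \cite{LM,BC}.

Random metrics in higher dimension can be built on a fixed Euclidean background \cite{Kendall,DGZ}. A lattice theory of gravity asks for more. There is no background, and the probability of a triangulation must be a product of factors that each see only a bounded neighbourhood. This leads to the question addressed here:
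\begin{quote}
\emph{Which random spaces are scaling limits of triangulated $d$-spheres with local weights?}
\end{quote}
We show that for $d\ge3$ there is one topological obstruction, one obstruction from computability, and no other.

\subsection{Earlier work and borrowed ideas}

Ferry and Okun \cite{FO} showed that simply connected polyhedra are limits of metrics on $S^d$ for $d\ge3$; see \cite{BGM} for a quantitative version. We prove the discrete version that we need by folding graphs in the manner of Stallings \cite{Stallings}.

On a fixed lattice, several objects produced by local rules have been characterized by computability: entropies \cite{HM}, limit measures of cellular automata \cite{HS}, and ground states \cite{GST}. Theorem~\ref{thm:class} is a result of this type in which the lattice itself is the random object. Drawing computations in tilings is classical, and the use of the recursion theorem to make a tile set simulate itself is taken from \cite{DRS}. The space in Theorem~\ref{thm:fractal} is a random, higher-dimensional relative of the snowspheres of \cite{Meyer}.

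We add two main ingredients. The first is a construction of spheres with arbitrary prescribed shapes and identical local statistics, which together form the full solution set of a local rule (Section~\ref{sec:reel}). The second is a bound on the number of triangulations that violate a rule in $k$ places (Section~\ref{sec:bounds}).

\subsection{Consequences for quantum gravity, and limitations}

Locality and background independence do not prevent a continuum limit with the topology of $S^4$, whether smooth or fractal. They also select almost nothing about its shape, even if one requires stability under changes of the local weights.

Our models are engineered, and their rules are very large. They are defined along sparse sequences of volumes. Those of Theorem~\ref{thm:class} have few configurations and are piecewise flat at small scales. That of Theorem~\ref{thm:fractal} has extensive entropy and is random at all scales, but its self-similarity is discrete. The coupling in Theorem~\ref{thm:soft} diverges, so we do not obtain a critical point of unconstrained triangulations at finite coupling. We also do not determine the scaling limit of triple-trees, or decide whether all triangulated $d$-spheres are exponentially many.

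\section{Local models and main results}

\subsection{Local rules and local weights}

Fix $d\ge3$. A \emph{triangulation} is a finite simplicial complex homeomorphic to $S^d$, up to isomorphism. Its \emph{size} is its number of $d$-simplices. The \emph{$r$-ball} $B_r(\sigma)$ of a $d$-simplex $\sigma$ is the subcomplex induced on the vertices within graph distance $r$ of $\sigma$, rooted at $\sigma$.

A \emph{local rule} $\cR$ is a finite set of rooted complexes together with a radius $r\ge1$. A pure $d$-complex obeys $\cR$ if all its $r$-balls belong to $\cR$. Let $\cT_N(\cR)$ be the set of triangulations of size $N$ that obey $\cR$. We require it to be non-empty for infinitely many $N$, and take all limits along these $N$.

The rule is \emph{certified} if some algorithm decides which connected complexes obeying it are spheres. For $d=3$ every rule is certified, because $S^3$ can be recognized \cite{Thompson}.

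A \emph{local weight} of range $r'$ is a positive function $w$ on $r'$-balls. It defines a random element $T_N$ of $\cT_N(\cR)$ by
\[
\mathbb P(T_N=T)\ \propto\ \prod_{\sigma}w\bigl(B_{r'}(\sigma)\bigr).
\]
The triangulations we construct have no automorphisms, so the usual symmetry factor would change nothing for them.

We write $aT$ for the vertex set of $T$ with $a$ times the graph distance. It carries the probability measure in which each $d$-simplex shares a mass $1/N$ equally among its vertices. Convergence takes place in the space of compact metric spaces with a probability measure, for the Gromov--Hausdorff--Prokhorov distance $d_{\rm GHP}$ \cite[Sec.~6]{Miermont09}.

\subsection{Classification of the scaling limits}

Let $\K$ be the closure of the set of simply connected compact length spaces with arbitrary probability measures. A law $\mu$ is \emph{limit-computable} if some algorithm prints a sequence of finite lists of finite spaces, with rational distances and masses, whose uniform laws converge weakly to $\mu$. No rate of convergence is required.

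\begin{theorem}\label{thm:class}
For a law $\mu$ on compact metric measure spaces, the following are equivalent.
\begin{enumerate}[label=(\roman*)]
\item $\mu$ is limit-computable and $\mu(\K)=1$.
\item There are a certified rule, a rational local weight and a computable sequence of positive rationals $a_N\to\infty$ such that $a_N^{-1}T_N$ converges in law to $\mu$.
\item There are a certified rule and such a sequence $a_N$ for which $a_N^{-1}T_N$ converges in law to $\mu$ for \textbf{every} local weight, of any range.
\end{enumerate}
\end{theorem}

Condition (i) holds for the round sphere and for the Brownian sphere. It holds for every random length metric on $S^d$ that is the limit of some computable discrete approximation.

\subsection{A self-similar sphere constructed from trees}

In the next model the number of configurations is exponential, and the scaling exponent matches the Hausdorff dimension of the limit.

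\begin{theorem}\label{thm:fractal}
For every $r'$ there are a certified rule $\cR$ and positive integers $c,N_0,\lambda,\kappa$, with $\alpha=\log\kappa/\log\lambda\in(d,d+1)$, such that the following holds.
\begin{enumerate}[label=$\blacktriangleright$]
\item $\cT_N(\cR)$ is non-empty exactly when $N=cN_0\kappa^q$ for an integer $q\ge0$. It is then in bijection with the sequences of $N_0$ complete $\kappa$-ary plane trees of height $q$ whose internal vertices are labelled by $\{1,2,3,4\}$. In particular
\[
|\cT_N(\cR)|=4^{(N/c-N_0)/(\kappa-1)}.
\]
\item For every local weight of range at most $r'$, the space $N^{-1/\alpha}T_N$ converges in law to the same random space $\mathbf S$.
\item Almost surely $\mathbf S$ is homeomorphic to $S^d$, and its balls of radius $\eps\le1$ have mass comparable to $\eps^\alpha$. In particular its Hausdorff dimension is $\alpha$. The law of $\mathbf S$ has no atoms.
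\end{enumerate}
\end{theorem}

\subsection{Summing over all triangulations}

For an arbitrary triangulation $T$, let $H(T)$ be the number of $d$-simplices whose $r$-ball is not in $\cR$. This is a local action with bounded density.

\begin{theorem}\label{thm:soft}
Let $\mu$ satisfy (i). The rule in (iii) can be chosen so that, for some $C$, all large $N$ and all $k\ge1$,
\[
\#\{T\text{ of size }N:\ H(T)=k\}\le\exp(Ck\log N\log\log N).
\]
Let $T_N$ be sampled among all triangulations of $S^d$ of size $N$ with probability proportional to $e^{-\beta_NH(T)}$, where $\beta_N/(\log N\log\log N)\to\infty$. Then $a_N^{-1}T_N$ converges in law to $\mu$, along the sizes for which $\cT_N(\cR)$ is non-empty.
\end{theorem}

\section{Tilings by cubes}

It is easier to work with labelled cubes. This section sets up that language and translates it back to triangulations.

\subsection{Gluings and tile sets}

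A \emph{gluing} is a connected collection of copies of $[0,1]^d$ whose facets are matched in pairs. Two matched facets are identified through a bijection between their $d-1$ free coordinates, so directions of edges are preserved. A \emph{hinge} is a face of codimension two. Crossing the facets that contain a hinge, one after the other, defines the walk around it. A gluing is a \emph{cubulation} if its cubes are embedded and any two of them meet in a common face or not at all. We write $Z^{(n)}$ for the subdivision of each cube of $Z$ into $n^d$ cubes.

A \emph{tile set} consists of:
\begin{enumerate}[label=-]
\item a finite set of labels, called tiles;
\item a set of permitted \emph{contacts}, each given by two tiles, a facet for each, and a bijection of coordinates;
\item a \emph{degree} $\deg(t,E)$ for each tile $t$ and each hinge $E$ of $[0,1]^d$.
\end{enumerate}
A \emph{tiling} is a gluing with a tile on each cube, subject to two conditions. Every matched pair is a permitted contact. The walk around a hinge $E$ of a cube with tile $t$ first returns to that hinge of that cube after $\deg(t,E)$ steps, and induces the identity on $E$. Tilings are finite unless stated otherwise. Their isomorphisms preserve tiles and coordinates.

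\begin{lemma}\label{lem:cover}
Let $A$ be a connected cubulated PL manifold, possibly with boundary. Give its cubes distinct tiles, and read off the contacts at interior facets and the degrees of interior hinges. Then a connected assembly of these tiles in which all interior facets are matched, and which respects these data, is a covering of $A$.
\end{lemma}

\begin{proof}
The dual graph of the assembly covers that of $A$, and the cycles around interior hinges lift to cycles. The dual graph with these cycles filled in has fundamental group $\pi_1(A)$.
\end{proof}

\subsection{Distances and local statistics}

On a cubulation, let $D$ be the path metric induced by the sup-norm on each cube. We use normalized volume as the measure. Subdivision by $n$ multiplies $D$ by $n$.

\begin{lemma}\label{lem:D}
The closed $1$-neighbourhood of a subcomplex is the union of the cubes that meet it. The distance between two subcomplexes is the least number of cubes in a chain joining them, consecutive cubes being required to touch.
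\end{lemma}

\begin{proof}
Fix a closed cell $C$. On each cube $C'$ let $\varphi$ be the sup-distance to the face $C\cap C'$, or $1$ if that face is empty. These functions agree on common faces, so $\varphi$ is $1$-Lipschitz for $D$. We have $\varphi(x)<1$ exactly when the smallest cell containing $x$ meets $C$. This gives the first claim, and shows that disjoint subcomplexes are at distance at least $1$. The second claim follows by taking successive neighbourhoods.
\end{proof}

Two tiled cubulations are \emph{$s$-equivalent} if there is a bijection between their cubes such that corresponding cubes have isomorphic closed $s$-neighbourhoods, as rooted tiled complexes.

\subsection{From tile sets to local rules}

\begin{lemma}\label{lem:rule}
Suppose that every tiling by $\sS$ is homeomorphic to a sphere or a torus, and that the spherical ones are PL cubulations of uniformly bounded vertex degree. Then there are a certified rule $\cR$, an integer $c$, and a bijection $Z\mapsto T(Z)$ from spherical tilings to triangulations obeying $\cR$, such that:
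\begin{enumerate}[label=(\alph*)]
\item $T(Z)$ subdivides each cube into $c$ simplices and has the same automorphisms as $Z$;
\item its graph distance differs from $2D$ by a bounded amount;
\item $(r'+1)$-equivalent tilings receive the same value under every local weight of range $r'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take the barycentric subdivision of $Z$. Number the vertices of each $d$-simplex $0,\dots,d$ according to dimension. Label the simplex by the tile of its cube and its position in that cube. Encode these finitely many labels by distinct words over $\{0,\dots,d\}$ of a common length $s$, all beginning with $0,1,\dots,d$.

Now write each word into its simplex by stacking. Insert a vertex in the simplex. If the next letter is $a$, pass to the small simplex in which the new vertex replaces the vertex numbered $a$, give the new vertex this number, and insert a vertex there. Continue to the end of the word. This defines $T(Z)$.

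A barycentric subdivision is a flag complex, so its vertices have degree at least $2d>d+1$. Hence $s+1$ rounds of removing all vertices of degree $d+1$ undo the stackings. The order of removal reveals the numbering and the word of every simplex. The cubes are then the stars of the vertices numbered $d$. This decoding has bounded range.

Take $r$ larger than this range by $10$, and let $\cR$ be the finite set of $r$-balls that occur in the $T(Z)$. In a connected complex obeying $\cR$ the decoding succeeds everywhere. It produces tiled cubes whose contacts, hinges and vertex stars are as in a tiling. The complex is therefore $T(Z)$ for some tiling $Z$. It is a sphere or a torus, and homology decides which.

Property (a) is now clear. Edges of the barycentric subdivision have $D$-length $1/2$, and two corners of a cube are joined by two edges through its centre. By Lemma~\ref{lem:D}, vertices of $Z$ are at graph distance exactly $2D$. Stacking does not change this, which gives (b). For (c), the $r'$-ball of a simplex lies in the $(r'+1)$-neighbourhood of its cube.
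\end{proof}

\subsection{One tile set that simulates many}

\begin{proposition}\label{prop:sim}
Fix $\Delta\ge4$. Consider a program that prints a finite or infinite sequence of pairs $(\sT_j,\ell_j)$, where $\sT_j$ is a tile set with degrees at most $\Delta$ and $\ell_j\ge3$ is an integer. From the text of the program one can compute a tile set $\sS$, with degrees at most $\Delta$, for which there is a computable increasing sequence $n_j\ge\ell_j$ with the following properties.

Apart from flat tori, the $\sS$-tilings are in bijection with the pairs $(j,Z)$ where $Z$ is a $\sT_j$-tiling. The tiling associated with $(j,Z)$ is a labelling of $Z^{(n_j)}$ with the same automorphisms as $Z$. Two $2$-equivalent $\sT_j$-cubulations give $n_j$-equivalent $\sS$-tilings.
\end{proposition}

\begin{proof}
Each cube carries five kinds of \emph{marks}.

\paragraph{Walls.} Some of its facets are declared to be walls. The other facets are matched by translation, and we write $e_a$ for the step across the upper facet in direction $a$. The wall marks in direction $a$ are unchanged by $e_b$ for $b\ne a$. A hinge has degree $4$ unless both its facets are walls, so the $e_a$ commute. A component under the $e_a$ is called a \emph{block}.

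\paragraph{Signs.} For $a\ne b$ there is a sign $s_{ab}=-s_{ba}\in\{-,0,+\}$. It is unchanged by $e_ae_b$ and by $e_c$ for $c\ne a,b$. Its consecutive values under $e_a$ are $(-,-)$, $(-,0)$, $(0,+)$ or $(+,+)$. It is not $+$ at a lower $a$-wall and not $-$ at an upper $a$-wall. A cube with $s_{ab}=0$ has a lower $a$-wall exactly when it has a lower $b$-wall, and likewise for upper walls.

A block without walls is a flat torus, and is the whole tiling. Suppose that a block has an $a$-wall. Since $e_b$ maps lines in direction $a$ bijectively to such lines, all of them are paths of one length $n$. Each contains a zero of $s_{ab}$. Following the diagonal of zeros in both directions shows that the lines in direction $b$ are also paths of length $n$. The block is thus a box with coordinates $x\in\{1,\dots,n\}^d$, and $s_{ab}$ is the sign of $x_a-x_b$.

\paragraph{Numbers.} A number $p$ is stored in a box by $d$ bits on each cube. The $a$-th bit is non-increasing under $e_a$ and unchanged by the other steps. The $a$-th and $b$-th bits agree where $s_{ab}=0$. So the $a$-th bit is the indicator of $x_a\le p$, for a unique $p\in\{0,\dots,n\}$. We store $2d+1$ numbers, meant to name the tile of the box and the tiles of its neighbours.

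\paragraph{Header.} This mark is constant on a block. For each facet of the box it gives the facet of the neighbour and the bijection of coordinates. For each hinge of the box it gives a degree, at most $\Delta$.

\paragraph{Machines.} We use deterministic one-tape Turing machines with several tracks, each of which always has the form $1\cdots10\cdots0$. They simulate counter machines, and so compute all computable functions \cite{Minsky}. A further track reads ``left of the head'', ``head'', ``right of the head'', in this order, and the state is written at the head. We impose these forms by conditions on consecutive cells. Two machines are drawn with $x_1$ as space and $x_2$ as time. Their diagrams are unchanged by $e_3,\dots,e_d$.

The first machine starts from an empty tape in the bottom row and runs the given program. At certain rows $n_1<n_2<\cdots$ it is in a special state, with a code for $\sT_j$ on one track. The top row must be such a row. The second machine starts in the top row and runs downwards. It reads this code, the stored numbers and the header. It accepts if they describe a tile of $\sT_j$ with its degrees and $2d$ permitted contacts, and it must have accepted by the bottom row.

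There are finitely many valid inputs for each $j$. The first machine waits long enough before entering the special state that $n_j$ exceeds $\ell_j$, all names of tiles, and the running time of the second machine on all valid inputs.

\medskip
Each condition so far concerns a window of $3^d$ cubes within a block. Let a tile of $\sS$ be an admissible pattern of marks on such a window, cut off at the walls. Permit a contact by translation when the overlapping patterns agree.

Permit a contact between two walls when both headers prescribe it, the wall marks agree in the tangential directions, and the tangential bits of each side's own number agree with the bits that the other side stores for this neighbour. A hinge between two walls has the degree given in the header.

The hinges of degree $4$ inside a wall force its matching to commute with tangential steps. So whole facets of boxes are matched, and all boxes have the same side $n_j$. No facet is matched to itself, since the small facet at its origin would then be matched to itself. The boxes therefore form a $\sT_j$-tiling. Conversely, a $\sT_j$-tiling determines all the marks.

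The marks in a box depend only on its tile and its contacts. The $n_j$-neighbourhood of a small cube lies in the $1$-neighbourhood of its box. This proves the last claim.
\end{proof}

\section{Spheres with prescribed shapes and equal statistics}\label{sec:reel}

The aim of this section is the following statement.

\begin{proposition}\label{prop:reel}
There is $\Delta=\Delta(d)$ with the following property. Let $X_1,\dots,X_M\in\K$, with $M$ divisible by $4$, and let $\eps>0$. There are a tile set and a rational $\eta\in(0,\eps)$ such that:
\begin{enumerate}[label=(\alph*)]
\item there are exactly $M$ tilings $K_1,\dots,K_M$, even if infinite tilings are allowed;
\item they are PL cubulations of $S^d$ without automorphisms, with more than $1/\eps$ cubes and at most $\Delta$ cubes at each vertex;
\item they are pairwise $2$-equivalent;
\item $d_{\rm GHP}(\eta K_i,X_i)<\eps$ for every $i$.
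\end{enumerate}
\end{proposition}

All $M$ shapes will be present in a single sphere, threaded on a closed tube. Most of the tube is a shortcut, which shrinks the shapes it passes through to a point. One section of it is not a shortcut and carries almost all the volume. Sliding the contents of the tube, like film in a projector, decides which shape is seen, and changes no local statistics. We call the resulting tile set a \emph{reel}.

\subsection{Approximation by graphs}

\begin{lemma}\label{lem:graph}
Let $X\in\K$ and $\eps>0$. For all small $\delta$, and then all large $k$, there are a finite connected graph $G$ with simply connected clique complex and a walk $v_0,\dots,v_k$ through all its vertices, such that $\delta G$ with the empirical measure of $v_1,\dots,v_k$ is within $\eps$ of $X$.
\end{lemma}

\begin{proof}
We may assume that $X$ is a simply connected length space. Take a finite $\theta$-net with $\theta\ll\delta^2$, and join points at distance at most $\delta$. Subdividing geodesics gives
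\[
d_X\le\delta\,d_G\le\delta\bigl\lceil d_X/(\delta-2\theta)\bigr\rceil .
\]

Realize a closed walk by geodesics and fill it by a disc in $X$. Triangulate the disc finely, including the midpoints of the geodesics among the vertices, and move each vertex to a nearest point of the net. This gives a disc in the clique complex. On its boundary, each edge $uv$ of the walk has been replaced by a path. The first half of that path is adjacent or equal to $u$, the second half is adjacent or equal to $v$, and the middle vertex belongs to both halves. So the path is homotopic to the edge, and the clique complex is simply connected.

If $G$ has no edge, add a pendant one. Approximate the measure by one on the net. Take a walk that visits all vertices and oscillates along an edge at each of them for a time proportional to its mass.
\end{proof}

\subsection{Drawing a graph in a box}

A \emph{$G$-colouring} of a cubical grid assigns a vertex of $G$ to each cube, so that touching cubes have equal or adjacent colours. A \emph{region} is a maximal set of cubes of one colour that is connected through facets. The colouring is \emph{faithful} if each vertex of $G$ has exactly one region and the regions of adjacent vertices share a facet.

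Colour the $k+1$ concentric layers of unit cubes in $[-k-1,k+1]^d$ by $v_0,\dots,v_k$, from the outside in. The \emph{axis} is the line $x_2=\dots=x_d=0$.

\begin{lemma}\label{lem:colour}
If the clique complex of $G$ is simply connected, some subdivision of this grid has a faithful colouring in which the cubes touching the axis or the boundary keep their initial colour.
\end{lemma}

\begin{proof}
Let $R$ be the graph of regions, adjacent when they share a facet. It maps to $G$. We use two moves. Each begins by dividing every cube into $7^d$.

\emph{Attaching.} In a cube of colour $w$, recolour the central small cube and one of its neighbours by $u$ and $v$. Here $u$ and $v$ are adjacent to $w$, and equal or adjacent to each other. This attaches an edge or a triangle to $R$.

\emph{Folding.} Suppose that two regions of colour $v$ are adjacent to a region $B$. Take a simple path of cubes from one to the other through $B$. Recolour by $v$ the small cubes along the broken line through their centres. Since $d\ge3$, the rest of $B$ stays connected. The effect on $R$ is exactly to identify the two vertices.

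Neither move recolours a small cube that touches the boundary of the box or an edge of the old grid. In particular the cubes along the axis keep their colours.

After all possible folds, $R\to G$ is locally injective. A walk from $v_0$ then has at most one lift starting at the outer region, and by attaching edges we can make sure that it has one. If two walks differ by a backtrack or across a triangle, attaching and folding makes their lifts end at the same region. Such coincidences survive later moves.

Choose a walk $p_v$ from $v_0$ to each vertex $v$. For every edge $uv$, simple connectivity joins $p_u\cdot uv$ to $p_v$ by finitely many of these elementary homotopies. We thus reach a folded $R$ in which the endpoints $s(v)$ of the lifts of the $p_v$ are adjacent whenever the vertices are. By local injectivity, the image of $s$ contains all its neighbours. As $R$ is connected, $s$ is an isomorphism.
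\end{proof}

\subsection{Construction of the reel}

\begin{proof}[Proof of Proposition~\ref{prop:reel}]
Apply Lemmas~\ref{lem:graph} and~\ref{lem:colour} to each $X_i$, with error $\eps/2$, a common small rational $\delta$, a common $k$ and a common grid. Let $G$ be the union of the graphs $G_i$ with their vertices $v_0$ identified.

Let $h$ be a large even integer and $L=2^h$. Subdivide the grids by a further factor $10h$ and rescale the cubes to unit size. The boxes then have side $m=O(h)$. Below, $O(\cdot)$ may depend on the colourings but not on $h$, while $C$ depends only on $d$.

\paragraph{The background.} The cubulated sphere $\partial([0,Mm/4]^2\times[0,m]^{d-1})$ contains the solid torus $(\mathbb R/Mm\mathbb Z)\times[0,m]^{d-1}$. Fill it with the $M$ coloured boxes, now called \emph{frames}, so that their axes form a circle. Colour the remaining cubes $v_0$. Let $\rho$ be the sup-distance to the circle, set to $m/2$ outside the solid torus.

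For $\rho\le10h$ the colour depends only on $x_1$. It changes at $2k$ places in each frame, and these places are the same in all frames.

Let $U$ be the barycentric subdivision. Give each vertex of $U$ the colour of a cube containing it, choosing near the axis a cube on the side of smaller $x_1$. The colours of a simplex form a clique. For a set $S$ of colours, let $g_S$ be the piecewise affine function that equals $1$ at vertices with colour in $S$ and $0$ at the others. For $\rho\le4h$ it depends only on $x_1$.

\paragraph{Cutting.} Fix $i$. A cube in the layer $l\le\rho\le l+1$, with $l<h$, receives the \emph{level}
\[
h+d(h-l)\ \text{ in frame } i,\qquad l\ \text{ in the other frames.}
\]
All other cubes have level $h$. The level $\Lambda$ of a simplex of $U$ is the largest level of a cube containing it.

Cut each open simplex into the sets on which $\lfloor2^\Lambda g_S\rfloor$ and $\lceil2^\Lambda g_S\rceil$ are constant for every $S$. These \emph{cells} are relatively open convex polytopes. A face of a simplex has level at least that of the simplex, so the boundary of a cell is a union of cells. Let $Y_i$ be the barycentric subdivision of this decomposition. It is a PL sphere whose vertices are the cells and whose edges are the incidences between them.

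Simplices of one colour are not cut. The levels of two incident simplices that both have several colours differ by at most $d$. On each simplex there are at most $2^{d+1}$ distinct functions $g_S$. Hence the degrees of $Y_i$ are bounded in terms of $d$.

\paragraph{Distances.} Retract $G$ onto $G_i$ by sending the other graphs to $v_0$. For a cell $y$, let $\pi(y)\in G_i$ be the retraction of one of the colours of the simplex carrying $y$. We claim that, for large $h$,
\begin{equation}\label{eq:dist}
\bigl|d_{Y_i}(y,y')-2L\,d_{G_i}(\pi y,\pi y')\bigr|\le CL .
\end{equation}

For the lower bound, let $f$ be the distance to $\pi(y)$ in $G_i$, pulled back to the vertices of $U$ and extended affinely. On each simplex, $f$ is an integer plus some $g_S$. Where it is not constant, the level is at least $h$. So $\lfloor Lf\rfloor+\lceil Lf\rceil$ is constant on cells and changes by at most $1$ between incident cells. It is at most $2L$ at $y$ and at least $2L\,d_{G_i}(\pi y,\pi y')-2L$ at $y'$.

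For the upper bound, two vertices of $U$ of the same colour are joined by $O(h)$ uncut edges, by faithfulness. The regions of adjacent colours share a facet far from the axis. There one passes between them along a single edge cut into $L$ pieces, at cost $2L$. Every colour outside $G_i$ occurs on the axis of its frame, where the level is $0$, and is therefore within $O(h)$ of the colour $v_0$.

It remains to join an arbitrary cell to a vertex of $U$ with any given colour of its simplex. If the cell lies in $\rho\le h$, first move straight out to $\rho=h+1$ at constant $x_1$. The $g_S$ are constant on the way, so this crosses $O(h)$ cells. We are now in a simplex of level $h$, and a segment to any of its vertices crosses at most $CL$ cells. This proves \eqref{eq:dist}.

\paragraph{Volume.} In frame $i$, the part $\rho\le h+1$ of each of the $2k$ changes of colour contains the same number of simplices of $Y_i$. This number is at least $L^{d+1}$. Everything else contains $O(h^dL^d)$ simplices. So the image of the volume under $\pi$ is the empirical measure of the walk, up to moving mass along single edges and an error that vanishes as $h\to\infty$. Therefore
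\[
d_{\rm GHP}\Bigl(\frac{\delta}{2L}Y_i,\ X_i\Bigr)\le\frac\eps2+C\delta+o(1).
\]

\paragraph{Cubes and tiles.} Let $K_i$ be the standard cubulation of $Y_i$, whose cells are the intervals in the poset of non-empty simplices. It divides each $d$-simplex $\sigma$ into the $d+1$ cubes $[\{u\},\sigma]$. Direct the edges by inclusion. The coordinates of $[\{u\},\sigma]$ correspond to the other vertices of $\sigma$; order them by the dimension of the cells they represent.

If $f$ is integer-valued and $1$-Lipschitz on $Y_i$, then $\min f+\max f$ differs by at most $1$ on two simplices that are corners of one cube. By Lemma~\ref{lem:D}, $D=2d_{Y_i}$ on the vertices of $Y_i$. Thus (d) holds with $\eta=\delta/4L$, once $\delta$ is small and $h$ is large.

Divide $K_i$ into the \emph{inner part} $B=\{\rho\le2h\}$, the \emph{buffer} $\Sigma=\{2h\le\rho\le3h\}$ and the \emph{outer part} $A=\{\rho\ge3h\}$. The last two do not depend on $i$. The group $\mathbb Z_M$ of rotations by whole frames acts freely on the buffer, and it carries the inner parts of the different $K_i$ to each other.

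Give distinct tiles to the cubes of $A$. Give one tile to each orbit of cubes of $\Sigma$. Give distinct tiles to the inner cubes of $K_1$, and transport them to $K_i$ by rotation. Read off the contacts and degrees from $K_1$. They are the same in every $K_i$.

Map $K_1$ to $K_i$ by the rotation on $\rho\le5h/2$ and by the identity elsewhere. This bijection of cubes preserves $2$-neighbourhoods, which proves (c). An isomorphism $K_i\to K_{i'}$ is the identity on $A$, hence on $\Sigma$. It respects the inner tiles only if $i=i'$, and it is then the identity. This completes (b).

\paragraph{There are no other tilings.} Cut a finite or infinite tiling into its outer, buffer and inner pieces. By Lemma~\ref{lem:cover}, these cover $A$, $\Sigma/\mathbb Z_M$ and $B$ respectively. The walk around a hinge of an interface makes one run on each side and must then close. Hence the pieces are glued along entire boundary components, compatibly with the projections to $\partial\Sigma/\mathbb Z_M$.

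We have
\[
A\cong B^2\times S^{d-2},\qquad \Sigma\cong S^1\times S^{d-2}\times[0,1],\qquad B\cong S^1\times B^{d-1}.
\]
The group $\Gamma=\pi_1(\Sigma)$ has index $M$ in the abelian group $\pi_1(\Sigma/\mathbb Z_M)$. It maps onto $\pi_1(A)$ and onto $\pi_1(B)$, and the two kernels generate $\Gamma$.

By surjectivity, each outer or inner piece has a connected interface. Each buffer piece has two boundary components. The tiling therefore has exactly one piece of each kind. The subgroup defining its buffer piece is contained in $\Gamma$ and contains both kernels, so it equals $\Gamma$. The three pieces are thus $A$, $\Sigma$ and $B$, and they are glued by deck transformations. The tiling is one of the $K_i$.
\end{proof}

\section{Scaling limits}

\subsection{Proof of the classification}\label{sec:class}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Clearly (iii) implies (ii).

Assume (ii). For each $N$ one can list $\cT_N(\cR)$ and compute the rational probabilities, so $\mu$ is limit-computable. Give a triangulation the path metric induced by half the $\ell_1$-distance between barycentric coordinates. This is a simply connected length space in which the vertices are $1$-dense. The affine extension of the graph distance to a vertex is $1$-Lipschitz, so the vertices are isometrically embedded. Hence $a_N^{-1}T_N$ is within $O(1/a_N)$ of the closed set $\K$, and (i) follows.

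Assume (i), and let $\nu_j\to\mu$ be the printed laws. A reel is built from finite data whose validity can be checked. We can therefore enumerate all pairs consisting of a reel and a positive rational $\eta$. To such a pair associate the uniform law $\chi$ on the spaces $\eta K_i$. Represent each space by its vertex set, with the mass of each cube shared among its corners. Let $g$ be the number of cubes, and put
\[
\operatorname{err}(\nu)=d_{\rm P}(\chi,\nu)+\eta+1/g,
\]
where $d_{\rm P}$ is the Prokhorov distance between laws.

Uniform laws on finite lists in $\K$ approximate $\mu$. By Proposition~\ref{prop:reel}, the infimum of $\operatorname{err}(\mu)$ over all pairs is $0$. Among the first $j$ pairs, compute one that minimizes $\operatorname{err}(\nu_j)$ to within $1/j$. Since $\nu_j\to\mu$, the selected pairs satisfy $\operatorname{err}(\mu)\to0$. Pass to a computable subsequence $(\sT_j,\eta_j)$ along which the number $g_j$ of cubes increases.

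Apply Proposition~\ref{prop:sim}, with any computable sequence $\ell_j$, and then Lemma~\ref{lem:rule}. The resulting rule is certified. Its sizes $N_j=c\,g_jn_j^d$ are increasing, and $\cT_{N_j}(\cR)$ consists of the triangulations $T(K_i^{(n_j)})$ of the $j$-th reel. They have equal weight for every local weight of range less than $n_j$.

Set $a_{N_j}=2n_j/\eta_j$, and $a_N=N$ for the other $N$. Then $a_{N_j}^{-1}T(K_i^{(n_j)})$ is within $O(\eta_j)$ of $\eta_jK_i$. This proves (iii).
\end{proof}

\subsection{The self-similar model}

\begin{proof}[Proof of Theorem~\ref{thm:fractal}]
Take a reel with $M=4$ in which $X_1,X_2$ are points and $X_3,X_4$ are unit intervals with Lebesgue measure. Fix an outer cube $e$ at distance at least $100$ from the buffer. Let $u_i$ be the mean distance to $e$ in $K_i$. By taking $\eps$ small, we make $u_3-u_1$ and $u_4-u_2$ larger than any constant needed below.

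Remove the unit cube at position $(2,3,2,\dots,2)$ from the grid $[0,5]^d$, and glue in $K_i$ minus the interior of $e$. This gives four cubulated PL balls $P_i$ with the same number $g>5^d$ of cubes. The removed cube is interior, and no diagonal of $[0,5]^d$ passes through its interior.

\paragraph{A tile set that simulates itself.} For a tiling $Z$, write $Z^*$ for any result of replacing each cube by one of the $P_i$. Given a tile set $\sS$, we build a tile set $\sS^*$ whose tilings are exactly the $Z^*$ for $\sS$-tilings $Z$.

Tile the $P_i$ as in the reel, with new distinct tiles on the cubes of the grid. Let every cube also record a tile $t$ of $\sS$, which is constant across interior contacts. On the boundary, permit the contacts induced by those of $t$. A boundary hinge inside a hinge $E$ of $[0,5]^d$ has degree $\deg(t,E)$, and the other boundary hinges have degree $4$.

The last step in the proof of Proposition~\ref{prop:reel} still applies, because $A$ has only lost an open ball, which does not change its fundamental group. So the cubes assemble into copies of the $P_i$. As in Proposition~\ref{prop:sim}, these are matched along whole facets and form an $\sS$-tiling.

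Let $\sT_0$ be the tile set of $\partial[0,1]^{d+1}$ with distinct tiles. It has a single tiling, by Lemma~\ref{lem:cover}. Fix $\Delta\ge4$ bounding the hinge degrees of the $P_i$, and fix a large $\ell$. For a program $p$, let $\sS(p)$ be the tile set of Proposition~\ref{prop:sim}.

Kleene's recursion theorem states that any computable transformation of programs maps some program to one with the same behaviour \cite{Rogers}. So there is a program $p$ that prints the single pair
\[
\bigl(\sS(p)^*\sqcup\sT_0,\ \ell\bigr).
\]
Put $\sS=\sS(p)$ and $n=n_1\ge\ell$. An $\sS$-tiling is then a flat torus, or $Z_0=(\partial[0,1]^{d+1})^{(n)}$, or $(Z^*)^{(n)}$ for a smaller $\sS$-tiling $Z$. By induction every tiling is homeomorphic to a sphere or a torus. The spheres are exactly those obtained from $Z_0$ by iterating
\[
Z_{q+1}=(Z_q^*)^{(n)} .
\]
They are cubulations. Each vertex star occurs in a subdivision of $Z_0$ or of some $P_i$, so the degrees are bounded. Lemma~\ref{lem:rule} now gives the rule $\cR$.

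\paragraph{Enumeration and weights.} Let $N_0=(2d+2)n^d$, $\kappa=gn^d$ and $\lambda=5n$. For $\ell\ge g$ we have $\lambda^d<\kappa<\lambda^{d+1}$. The tiling $Z_q$ has $N_0\kappa^q$ cubes. It has no automorphisms, and it determines the choice made at every cube of the earlier generations. Number the cubes of the four $P_i$ compatibly with the bijections of the reel. This gives the encoding by trees and the count.

If $Z$ and $Z'$ are $1$-equivalent, then any $Z^*$ and $Z'^*$ are $2$-equivalent. Indeed, a $2$-neighbourhood that meets a buffer or an inner part lies within one copy of the reel, where Proposition~\ref{prop:reel}(c) applies. Any other is determined by its position and by the $1$-neighbourhood of the substituted cube.

By induction, all tilings of generation $q$ are $n$-equivalent. For $\ell>r'$, every weight of range at most $r'$ therefore gives the uniform law. Under this law the choices are independent, which couples all generations.

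\paragraph{The limit.} Sending the interior vertices of each grafted ball to a corner of the removed cube maps chains of cubes in $Z^*$ to chains in $Z^{(5)}$. Conversely, the diagonals of $[0,5]^d$ and of its faces survive the grafting. By Lemma~\ref{lem:D}, one generation multiplies distances between vertices by exactly $\lambda$, and distances between subcomplexes by at least $\lambda$. The metrics $\lambda^{-q}D$ thus define one metric $\mathbf d$ on the vertices of all generations.

Fix PL homeomorphisms $P_i\to[0,5]^d$ that are the identity on the boundary. If $\ell$ exceeds their Lipschitz constants, they place each new cube in its parent by a map that contracts by a factor at least $2$. So the $Z_q$ become nested decompositions of the fixed sphere $Z_0$, with mesh at most $2^{-q}$.

For a point $x$, choose a corner $x_q$ of a cube of generation $q$ containing $x$. Then $\mathbf d(x_q,x_{q+1})\le b\lambda^{-q}$, where $b$ depends only on the $P_i$. Set $\mathbf d(x,y)=\lim\mathbf d(x_q,y_q)$. After enlarging $b$, we have:
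\begin{enumerate}[label=-]
\item every cube of generation $q$ has diameter at most $b\lambda^{-q}$;
\item disjoint cubes of generation $q$ are at distance at least $\lambda^{-q}$.
\end{enumerate}
The second property shows that $\mathbf d$ separates points, and the first that it is continuous. By compactness it induces the topology of the sphere.

Let $\nu$ be the image of the uniform measure on infinite nested sequences of cubes. A closed ball of radius $b\lambda^{-q}$ contains a cube of generation $q$. An open ball of radius $\lambda^{-q}$ meets boundedly many of them. So balls of radius $\eps$ have mass comparable to $\eps^\alpha$.

The space $\frac12\lambda^{-q}T(Z_q)$ is within $O(\lambda^{-q})$ of $(S^d,\mathbf d,\nu)$. Since $N^{1/\alpha}$ is a constant multiple of $\lambda^q$, the convergence follows.

\paragraph{Absence of atoms.} Consider the invariant $I=\iint\mathbf d\,d\nu\,d\nu$. Change the choice at one cube of generation $q$ from $i\in\{1,2\}$ to $i+2$, keeping all other labels in the trees. Let $W$ be the grafted ball and $w$ its mass. Measure lengths in units of the cubes of $Z_q^*$. For large $\ell$, every point of such a cube is within $2$ of its corners, so $\partial W$ has diameter at most $6$.

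In any late generation, a shortest chain between two points outside $W$ stays within distance $10$ of $\partial W$ while it is inside $W$. It never reaches the buffer. Distances between points outside $W$ are therefore unchanged.

Let $o\in\partial W$. For $x\in W$ and $y\notin W$, the distance $\mathbf d(x,y)$ differs from $\mathbf d(x,o)+\mathbf d(o,y)$ by at most $12$. The mean of $\mathbf d(x,o)$ over $W$ is $u_i$ up to an absolute constant. So $I$ increases by at least
\[
2w(1-w)(u_{i+2}-u_i-C)-C'w^2,
\]
where $C$ is absolute and $C'$ depends only on the $P_i$. This is positive for large $q$.

Condition on the labels of all other generations, and on the parities of the labels of generation $q$. Then $I$ is a strictly increasing function of $N_0\kappa^q$ independent fair bits, so each of its level sets is an antichain. By Sperner's theorem, such a set has probability $O(\kappa^{-q/2})$. Letting $q\to\infty$ shows that $I$ has no atoms.
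\end{proof}

\section{Enumeration of triangulations with defects}\label{sec:bounds}

It remains to prove Theorem~\ref{thm:soft}. We bound the number of triangulations by giving each a short description. A \emph{pointer} is an integer of $O(\log N)$ bits.

\subsection{Partial tilings}

In a \emph{partial tiling}, facets may be left unmatched. The condition at a hinge is imposed only when the walk around it can be continued for the prescribed number of steps. In this section, distances between cubes are measured in the dual graph.

\begin{lemma}\label{lem:partial}
From a reel one can compute a number $F$ such that every connected partial tiling with $b\ge1$ unmatched facets has at most $Fb$ cubes.
\end{lemma}

\begin{proof}
Consider the rooted partial tilings of radius exactly $R$ that have no unmatched facet at distance less than $R$ from the root. For each $R$ they can be listed. If they existed for all $R$, K\"onig's lemma would give an infinite tiling, contrary to Proposition~\ref{prop:reel}(a). Search for an $R$ for which there is none. Every cube of a partial tiling as in the statement is then within $R$ of an unmatched facet, and we take $F=(2d)^{R+1}$.
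\end{proof}

In Section~\ref{sec:class} we now choose $\ell_j=2^{2^{F_j}}$, where $F_j$ is this number for $\sT_j$. Let $\sS$ be the resulting tile set.

Call a cube of a partial $\sS$-tiling \emph{singular} if it is within distance $\Delta+3d$ of an unmatched facet. Near every other cube, all the conditions of Proposition~\ref{prop:sim} hold. An \emph{$s$-leaf} is a component under $e_1,\dots,e_s$, so that the $d$-leaves are the blocks. A leaf is singular if it contains a singular cube, and regular otherwise.

\begin{lemma}\label{lem:flat}
In a partial tiling with at most $N$ cubes, an $s$-leaf with $k\ge1$ singular cubes can be described, together with its marks, by $O(k)$ pointers.
\end{lemma}

\begin{proof}
We use induction on $s$, the case $s=0$ being a single cube. The singular $(s-1)$-leaves in the given leaf need $O(k)$ pointers in total.

On a regular $(s-1)$-leaf the steps commute, so the leaf is the product of a box and a flat torus. Each of $e_s^{\pm1}$ is either undefined on it or maps it isomorphically onto another leaf. The regular leaves thus form maximal \emph{stacks}, each the product of a leaf and an interval. By connectedness, at least one end of every stack is attached to a singular leaf. There are therefore at most $2k$ stacks.

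The shape of a stack needs $O(1)$ pointers: its side lengths, and the Hermite normal form of a lattice of index at most $N$. Its marks also need $O(1)$ pointers. On the universal cover, each sign and each stored bit is a monotone function of some $x_a$ or some $x_a-x_b$, so it is constant or given by a threshold. A row of a machine is given by a state and one threshold per track. It determines the later rows, and the diagram is constant in the directions $3,\dots,d$. So it suffices to give the earliest row of each machine, or any row if time is periodic.

It remains to describe $e_s^{\pm1}$ on the singular leaves. Deleting their singular cubes leaves $O(k)$ components. On each component, $e_s^{\pm1}$ commutes with $e_1,\dots,e_{s-1}$, so it is determined by one value. We record these values and the values at the singular cubes.
\end{proof}

\subsection{The bound on the number of triangulations}

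\begin{proof}[Proof of Theorem~\ref{thm:soft}]
Let $T$ have size $N$ and $H(T)=k\ge1$. Call a $d$-simplex bad if its ball is not in $\cR$, and good otherwise. Vertices of good simplices have bounded degree. Every vertex on a shortest path from a good simplex to the bad ones lies in a good simplex. Hence only $O(k)$ simplices lie within any fixed distance of a bad one.

Away from these simplices, the decoding of Lemma~\ref{lem:rule} succeeds. It gives a partial $\sS$-tiling $Z$, possibly disconnected, that covers all but $O(k)$ simplices. It has $O(k)$ unmatched facets, and at least one in each component. A triangulated manifold is determined by the gluings of its $d$-simplices along faces of codimension one. So $T$ is determined by $Z$ and $O(k)$ pointers. In turn, $Z$ is determined by its matchings, its marks, and the tiles of its $O(k)$ singular cubes.

By Lemma~\ref{lem:flat}, the singular blocks need $O(k)$ pointers. A component of their walls in direction $d$ is a singular $(d-1)$-leaf or an end of a stack, so there are $O(k)$ of them. The same count applies in the other directions. After the singular cubes are deleted there are still $O(k)$ components. On each, the matching across the wall commutes with tangential steps and is determined by one value. These matchings need another $O(k)$ pointers.

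Every regular block is a complete box of some side $n_j$, as in Proposition~\ref{prop:sim}. Each of its facets is matched to a whole wall component. The regular blocks thus form partial $\sT_j$-tilings, for various $j$. These have $O(k)$ unmatched facets in total, and at least one in each component.

Every $j$ that occurs satisfies $\ell_j\le n_j\le N$, hence $F_j\le\log_2\log_2N$. By Lemma~\ref{lem:partial}, there are $O(k\log\log N)$ regular blocks. Each needs $O(1)$ pointers, for its side, its numbers, its header and its neighbours.

Altogether, $T$ is described by $O(k\log\log N)$ pointers, which is the stated bound. Consequently
\[
\sum_{T:\,H(T)\ge1}e^{-\beta_NH(T)}\le\sum_{k\ge1}e^{-k(\beta_N-C\log N\log\log N)}\longrightarrow0 .
\]
Each element of the non-empty set $\cT_N(\cR)$ has weight $1$. The law of $T_N$ therefore approaches the uniform law on $\cT_N(\cR)$ in total variation, and Theorem~\ref{thm:class}(iii) gives the convergence.
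\end{proof}

\end{document}
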